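\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hi}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\sh}{\sqrt\hbar}
\newcommand{\q}{\mathsf q}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
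\DeclareMathOperator{\vol}{vol}

\title{Strict Quantizations Are Toeplitz Quantizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I show that every strict quantization of a compact symplectic manifold is asymptotically the Toeplitz quantization defined by a sequence of Hilbert bundles, with an error of optimal order. This extends Hawkins' functorial quantization of vector bundles to all strict quantizations. For matrix algebras it gives an index formula and a complete classification, which settles a conjecture of Ioos, Kazhdan and Polterovich.
\end{abstract}

\maketitle

\section*{Introduction}

There are two ways to say what a quantization of a compact symplectic manifold is. The first is axiomatic (see \cite{lan}): functions are sent to operators so that, as $\hbar\to0$, products go to products and Poisson brackets go to commutators. The second is the Toeplitz construction \cite{bms}, which starts from a line bundle of curvature $-i\omega/\hbar$ and compresses functions to the kernel of a Dolbeault operator. Most geometric results have been proved only for the second kind.

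Vector bundles are an example. For the Toeplitz and geometric quantizations of a compact K\"ahler manifold, Hawkins \cite[Thms.~3.8, 7.1]{haw} turned bundles with connections functorially into projective modules, whose sizes are given by an index formula. The Toeplitz calculus has since been extended to prequantizable symplectic manifolds \cite{mm2} and developed for maps between bundles \cite{aik,yau}. All of this work takes the line bundle as given. Starting from axioms, Ioos, Kazhdan and Polterovich \cite[Thm.~1.8]{ikp} proved that a matrix quantization of $S^2$ or $\mathbb T^2$ is Toeplitz up to $O(\hbar)$. They assumed a second order expansion of the product, and matrices of less than twice the expected size. They conjectured that on any closed symplectic manifold the size of the matrices determines the quantization.

In this paper I show that the two descriptions have the same content, once the line bundle is allowed to have higher rank and approximate curvature. If the axioms hold with error $\eps$, then the quantization is Toeplitz with error $O(\eps)$ (Thm.~\ref{main}). No complex structure, integrality, expansion or bound on the dimension is assumed, and the algebras may be arbitrary. Hawkins' functor then exists for every strict quantization (Thm.~\ref{modules}), and his index formula has a counterpart for every matrix quantization (Thm.~\ref{growth}). Matrix quantizations are classified up to $o(1)$ by the $K$-classes of their bundles. When $\eps=\hbar$, they are classified up to $O(\hbar)$ by the isomorphism classes (Thm.~\ref{class}). The conjecture turns out to be false in general, and true for all surfaces in a sharp range of dimensions (Cor.~\ref{conj}).

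The bundle is recovered from the states that are best localized at each point. These are the quasi-coherent states of matrix model physics, where their Berry curvature is expected to reproduce the symplectic form \cite{imm,ste}. I select them with the Gaussian from von Neumann's uniqueness proof \cite{vn}, and differentiate them with the leading term of Fedosov's connection \cite{fed}. The classification also uses a uniqueness theorem of Lin \cite{lin} and the stable rank theory of Warfield and Rieffel \cite{war,rie}.

\section{Generalities}

Let $(M,\omega)$ be a compact, connected symplectic manifold of dimension $2n>0$. Fix a compatible almost complex structure $J$, and embed $M$ in $\R^m$ isometrically for the metric $u\cdot v=\omega(u,Jv)$. The dot product is extended complex-bilinearly. Regard $J_x$ as an antisymmetric $m\times m$ matrix that vanishes on the normal space at $x$. The Poisson bracket is $\{f,g\}=\grad f\cdot J\grad g$, so the coordinate functions $\xi^a$ satisfy $\{\xi^a,\xi^b\}=J^{ab}$. Repeated indices are summed.

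\begin{definition}
A \emph{strict quantization} consists of positive numbers $\hbar_N\to0$, nonzero unital C$^*$-algebras $\A_N$, and continuous, unital, $*$-linear maps $Q_N:C^\infty(M)\to\A_N$ with the following property. For all $f$ and $g$, the sequence $Q_N(f)$ is bounded, and
\begin{gather}
Q_N(f)Q_N(g)-Q_N(fg),\label{mult}\\
\hbar_N^{-1}[Q_N(f),Q_N(g)]-iQ_N(\{f,g\})\label{dirac}
\end{gather}
tend to $0$ in norm. It has \emph{rate} $\eps_N$, where $\hbar_N\le\eps_N\to0$, if both are bounded by $C\eps_N\norm f_{C^p}\norm g_{C^p}$ for some $C$ and $p$. It is \emph{regular} if this bound on \eqref{mult} holds with $\hbar_N$ in place of $\eps_N$.
\end{definition}

Every strict quantization has a rate. Indeed, by the Banach--Steinhaus theorem, $Q_N$, \eqref{mult} and \eqref{dirac} are bounded in terms of one $C^p$ norm, uniformly in $N$. The convergence is therefore uniform on the unit ball for the $C^{p+1}$ norm, which is precompact in $C^p$.

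Fix faithful unital representations of the $\A_N$ on Hilbert spaces $H_N$. A \emph{matrix quantization} is one with $\dim H_N<\infty$ and $\A_N=\End H_N$.

I shall usually omit the index $N$, and all statements are for $N$ sufficiently large. Constants are independent of $N$ and of points of $M$. They depend on test functions only through continuous seminorms. Put $\delta:=\sqrt\eps$, so that
\[
\hbar\le\sh\,\delta\le\eps .
\]

\begin{definition}
Quantizations $Q$ and $Q'$ with the same $\hbar$ are \emph{$O(\kappa)$-equivalent} if there are unitaries $U:H\to H'$ such that $UQ(f)U^*-Q'(f)=O(\kappa)$ for every $f$. The same definition applies to $o(\kappa)$.
\end{definition}

For $z\in\R^m$ and $v\in\co^m$, write
\[
X^a:=Q(\xi^a),\qquad y^a:=\hbar^{-1/2}(X^a-z^a),\qquad y_v:=v^ay^a .
\]
Unless stated otherwise, $z$ is the point $x\in M$ under discussion.

\begin{definition}
A vector $s\in H$ is a \emph{ground state} at $x$, with constant $K$, if $\norm{y^as}\le K\norm s$ for all $a$, and $\norm{y_vs}\le K\delta|v|\norm s$ for all $v\in T^{1,0}_xM$.
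\end{definition}

\section{Toeplitz Quantization}

A \emph{Hilbert bundle} will mean the image of a nonzero, norm-smooth, projection-valued function on $M$. Its rank may be infinite. Connection forms are norm-smooth.

\begin{definition}
A sequence of Hilbert bundles $F$ with unitary connections is \emph{admissible}, with rate $\eps$, if the curvatures satisfy $i\hbar R^F=\omega+O(\eps)$, uniformly on $M$ and in operator norm.
\end{definition}

Admissible line bundles of rate $\hbar$ always exist. To find them, choose integral classes within a bounded distance of $[\omega]/2\pi\hbar$, and represent the differences by harmonic forms.

Let $S=\Lambda^{0,*}T^*M$, with its Clifford connection, and let $\q$ be its degree operator. Let $D$ be the spin$^c$ Dirac operator on $S\otimes F$. Write $\nabla''$ for the $(0,1)$ part of a connection.

\begin{definition}
$\Hi:=\ker D$, $\Pi$ is the orthogonal projection onto $\Hi$, and $\Pi^\perp:=1-\Pi$. The \emph{Toeplitz quantization} of $F$ is $T(f)=T_F(f):=\Pi f\Pi$, acting on $\Hi$.
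\end{definition}

The estimates for $D$ are proved in the appendix. To apply them near a point $x$, define the \emph{blow-up} of a section $s$. Its value at $\eta\in T_xM$ is $\hbar^{n/2}s(\exp_x\sh\,\eta)$, parallel transported to $x$ along the ray. In a radial gauge the connection form is $\int_0^1tR_{t\eta}(\eta,\cdot)\,dt$. So on any fixed ball $\mathbb B=\{|\eta|\le R\}$, the operator $\sh\,\nabla_w$ becomes $\partial_w-\frac i2\omega(\eta,w)+O(\delta)$. Here
\begin{equation}\label{radial}
\partial_w-\tfrac i2\omega(\eta,w)=
\begin{cases}
\partial_w-\frac12w\cdot\eta,&w\in T_x^{1,0}M,\\
\partial_w+\frac12w\cdot\eta,&w\in T_x^{0,1}M.
\end{cases}
\end{equation}
On $\mathbb B$, the type decomposition and the grading of $S$ differ by $O(\sh)$ from those at $x$.

\begin{thm}\label{converse}
If $F$ is admissible with rate $\eps$, then $T_F$ is a regular strict quantization with rate $\eps$.
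\end{thm}
\begin{proof}
The required bounds follow from Lemma~\ref{spec}(d). It remains to see that $\Hi\ne0$. Let $s$ have blow-up $e^{-|\eta|^2/4}\zeta$, with $0\ne\zeta\in F_x$, cut off at a large fixed radius. By \eqref{radial} and \eqref{weitz}, $\hbar\norm{Ds}^2<\norm s^2$. Now apply Lemma~\ref{spec}(a).
\end{proof}

\begin{lem}\label{gauss}
Given $K$, there are a fixed ball $\mathbb B$, a constant $c>0$, and uniformly bounded linear maps $\lambda_x:\Hi\to F_x$, continuous in $x$, with the following property. If $s$ is a unit ground state of $T$ at $x$ with constant $K$, then $\norm{\lambda_xs}\ge c$, and the blow-up of $s$ equals $e^{-|\eta|^2/4}\lambda_xs+O(\delta)$ in $L^2(\mathbb B)$.
\end{lem}
\begin{proof}
Lemma~\ref{spec}(c) gives
\begin{equation}\label{ys}
y_vs=\hbar^{-1/2}v\cdot(\xi-x)\,s+\sh\,\nabla_{\grad(v\cdot\xi)}s+O(\delta).
\end{equation}
Since $\sh\,\nabla s=O(1)$, it follows that $\hbar^{-1/2}(\xi-x)s=O(1)$. We can therefore fix $R$ so that the blow-up $\sigma$ of $s$ has norm at least $\frac12$ in $L^2(\mathbb B)$.

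For $w\in T_x^{0,1}M$, Lemma~\ref{spec}(b) and \eqref{radial} give
\[
(\partial_w+\tfrac12w\cdot\eta)\sigma=O(\delta)\quad\text{in }L^2(\mathbb B).
\]
For $w\in T_x^{1,0}M$, the same equation follows from \eqref{ys}, \eqref{radial} and $y_ws=O(\delta)$. Hence $d(e^{|\eta|^2/4}\sigma)=O(\delta)$. By the Poincar\'e inequality, $e^{|\eta|^2/4}\sigma$ is within $O(\delta)$ of its mean over $\mathbb B$. Let $\lambda_xs$ be the degree $0$ component of this mean. The other components are $O(\delta)$, because $\q s=O(\delta)$.
\end{proof}

\section{Regularization}

We are going to examine $Q$ at the length scale $\sh$, which may be much smaller than the error $\eps$. The product must first be improved.

Let $\pi$ be the nearest-point retraction of a tubular neighborhood onto $M$. Let $\chi$ be a real cutoff function, compactly supported there and equal to $1$ near $M$. Extend $f\in C^\infty(M)$ to $\R^m$ by $\tilde f:=\chi\cdot(f\circ\pi)$.

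\begin{lem}\label{regular}
If $Q$ has rate $\eps$, then there is a regular strict quantization $\tilde Q$ of rate $\eps$, in the same algebras, with $\tilde Q(f)=Q(f)+O(\eps)$.
\end{lem}
\begin{proof}
In this proof, constants may grow polynomially in $k,k'\in\R^m$. The derivative of $e^{-itk\cdot X}Q(e^{itk\cdot\xi})$ in $t$ is $O(\eps)$, so
\begin{equation}\label{expQ}
e^{ik\cdot X}=Q(e^{ik\cdot\xi})+O(\eps).
\end{equation}
For self-adjoint $a$ and $b$, we have $\norm{e^{ia}e^{ib}-e^{i(a+b)}}\le\frac12\norm{[a,b]}$ and
\[
[e^{ia},e^{ib}]=-\int_0^1\!\!\int_0^1e^{isa}e^{itb}[a,b]e^{i(1-t)b}e^{i(1-s)a}\,ds\,dt .
\]
Take $a=k\cdot X$ and $b=k'\cdot X$. Then $[a,b]=O(\hbar)$, and by \eqref{dirac} and \eqref{expQ} the last display equals $i\hbar Q(\{e^{ik\cdot\xi},e^{ik'\cdot\xi}\})+O(\hbar\eps)$.

For $\Phi=\int\hat\Phi(k)e^{ik\cdot\xi}dk\in C_c^\infty(\R^m)$, put $\Phi(X):=\int\hat\Phi(k)e^{ik\cdot X}dk$. Integrating the estimates above gives
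\begin{align*}
\Phi(X)&=Q(\Phi|_M)+O(\eps),\\
\Phi(X)\Psi(X)&=(\Phi\Psi)(X)+O(\hbar),\\
[\Phi(X),\Psi(X)]&=i\hbar Q(\{\Phi|_M,\Psi|_M\})+O(\hbar\eps).
\end{align*}

Choose $\Psi$ equal to $0$ on $M$ and to $1$ on the support of $\chi^2-\chi$. If $\Phi$ is supported in that set, then $\Phi(X)(1-\Psi(X))=O(\hbar)$, while $\Psi(X)=O(\eps)$. Hence $\Phi(X)=O(\hbar)$. This applies to $\Phi=\tilde f\tilde g-\widetilde{fg}$. It also shows that $\chi(X)(1-\chi(X))=O(\hbar)$, and since $\chi(X)=1+O(\eps)$, that $1-\chi(X)=O(\hbar)$. For any fixed $x_0\in M$,
\[
\tilde Q(f):=\tilde f(X)+f(x_0)(1-\chi(X))
\]
therefore has the required properties.
\end{proof}

\section{Ground States}\label{ground}

Throughout this section, $Q$ is regular with rate $\eps$.

\subsection{Weyl calculus}
For a Schwartz function $u(\eta)=\int\hat u(k)e^{ik\cdot\eta}dk$ on $\R^m$, define
\[
\Op_z(u):=\int\hat u(k)e^{ik\cdot y}dk=\int\hat u(k)\,e_k\,e^{-ik\cdot z/\sh}dk,
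\qquad e_k:=e^{ik\cdot X/\sh}.
\]
The errors in the axioms need not be localized, so pointwise bounds on these operators will not be enough. We also need bounds that can be integrated over $M$.

\begin{definition}
A measurable family of operators $(B_x)_{x\in M}$ is $\cO(\kappa)$ if $\norm{B_x}=O(\kappa)$ and
\[
\hbar^{-n}\int_M\norm{B_x\psi}^2dx\le C\kappa^2\norm\psi^2\qquad(\psi\in H).
\]
\end{definition}
This property is preserved by multiplication \emph{on the left} by a uniformly bounded family.

\begin{lem}\label{fourier}
Let $b$ be a continuous operator-valued function with $\norm{b(k)}\le\kappa(1+|k|)^{-2m}$, and let $B_z=\int b(k)e^{-ik\cdot z/\sh}dk$. Then $B=\cO(\kappa)$ on $M$, and
\begin{equation}\label{planch}
\hbar^{-m/2}\int_{\R^m}\norm{B_z\psi}^2dz=(2\pi)^m\int\norm{b(k)\psi}^2dk .
\end{equation}
\end{lem}
\begin{proof}
The pointwise bound is clear, and \eqref{planch} is Plancherel's theorem. That theorem also bounds the Sobolev $H^m$ norm of $\zeta\mapsto B_{\sh\zeta}\psi$ by $C\kappa\norm\psi$. By the Sobolev inequality, $\norm{B_x\psi}$ is bounded by a constant times the $H^m$ norm of this function on the unit ball about $x/\sh$. Square this and integrate over $M$. Any given $\zeta$ lies in that ball only for a set of $x$ of volume $O(\hbar^n)$.
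\end{proof}

In particular, $\Op(u)=\cO(1)$.

\begin{lem}\label{weyl}
For a Schwartz function $u$ and for $f\in C^\infty(M)$,
\begin{align}
y^a\Op(u)&=\Op(\eta^au+\tfrac i2J_x^{ab}\partial_bu)+\cO(\delta),\label{w1}\\
[\Op(u),Q(f)]&=i\sh\,(J\grad f)^a\Op(\partial_au)+\cO(\sh\,\delta),\label{w2}\\
Q(f)\Op(u)&=(f(x)+\sh\,y_{\grad f})\Op(u)+\cO(\sh\,\delta).\label{w3}
\end{align}
If $\nu$ is a bounded normal vector field, then
\begin{equation}\label{w4}
\Op((\nu\cdot\eta)u)=\cO(\delta).
\end{equation}
The function $u$ may depend measurably on $x$ within a bounded set of Schwartz functions. So may $f$ in \eqref{w3}, within a bounded subset of $C^\infty(M)$.
\end{lem}
\begin{proof}
First let $u$ be independent of $x$. By \eqref{dirac},
\[
\frac d{dt}e_{tk}Q(f)e_{-tk}=-\sh\,k_a\,e_{tk}Q(\{\xi^a,f\})e_{-tk}+O(\sh\,\eps|k|).
\]
Using this twice gives
\begin{equation}\label{conjk}
e_kQ(f)e_{-k}=Q(f)-\sh\,k_aQ(\{\xi^a,f\})+O\bigl(\sh\,\delta(1+|k|)^2\bigr).
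\end{equation}
By Lemma~\ref{fourier}, this is \eqref{w2} with $Q(\{\xi^a,f\})$ in place of $(J\grad f)^a$. Duhamel's formula, together with \eqref{conjk} for $f=\xi^a$, gives
\[
-i\,\partial_{k_a}e^{ik\cdot y}=\bigl(y^a+\tfrac12Q(J^{ab})k_b+O(\delta(1+|k|)^2)\bigr)e^{ik\cdot y},
\]
where the error term is an operator independent of $z$. Integrating against $\hat u$, we find that for all $z\in\R^m$,
\begin{equation}\label{w0}
y^a\Op(u)=\Op(\eta^au)+\tfrac i2Q(J^{ab})\Op(\partial_bu)+B_z,
\end{equation}
where $B$ is as in Lemma~\ref{fourier} with $\kappa=O(\delta)$.

Thus $y^a\Op(u)=\cO(1)$. On $M$ we have $y^a=O(\hbar^{-1/2})$ and $[y^a,Q(J^{bc})]=O(\sh)$, so \eqref{w0} also gives $y^ay^b\Op(u)=\cO(\delta/\sh)$. Now expand $\tilde f$ at $x$ by Taylor's formula with integral remainder, and use regularity:
\[
Q(f)=f(x)+\sh\,y_{\grad f}+\hbar\,Q(f_{ab})y^ay^b+O(\hbar).
\]
The functions $f_{ab}$ depend on $x$ but are bounded in $C^\infty(M)$. This proves \eqref{w3}, also when $f$ depends on $x$. In particular, $Q(g)\Op(u)=g(x)\Op(u)+\cO(\sh)$ for any $g$, which completes the proofs of \eqref{w1} and \eqref{w2}.

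Taking $f=\nu\cdot(\xi-x)$ in \eqref{w3} gives $y_\nu\Op(u)=\cO(\delta)$. Since $J\nu=0$, \eqref{w4} follows from \eqref{w1}.

Finally, if $u$ depends on $x$, expand it in Hermite functions. The coefficients are scalars that decrease rapidly, uniformly in $x$. The Schwartz seminorms of the Hermite functions grow polynomially, so the estimates can be summed.
\end{proof}

\subsection{The bundle}
Let $\gamma(\eta):=2^ne^{-|\eta|^2}$, and let $G:=\Op(\gamma)$. This is self-adjoint and depends smoothly on the base point.

\begin{lem}\label{idem}
$G^2=G+\cO(\delta)$.
\end{lem}
\begin{proof}
The function $u_t(\eta)=e^{itk\cdot\eta}\gamma(\eta+\frac t2J_xk)$ satisfies
\[
\partial_tu_t=ik_a(\eta^au_t+\tfrac i2J_x^{ab}\partial_bu_t).
\]
By \eqref{w1}, the derivative of $e^{-itk\cdot y}\Op(u_t)$ is $\cO(\delta)$, with a constant that is polynomial in $k$. So $e^{ik\cdot y}G=\Op(u_1)+\cO(\delta)$. Integrate this against $\hat\gamma(k)=2^n(4\pi)^{-m/2}e^{-|k|^2/4}$. The integral is Gaussian, and gives
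\[
G^2=\Op(e^{-|\eta_\perp|^2}\gamma)+\cO(\delta),
\]
where $\eta_\perp$ is the normal component of $\eta$. Since
\[
(1-e^{-|\eta_\perp|^2})\gamma=\eta_\perp^a\cdot\eta_\perp^a\,\gamma\int_0^1e^{-t|\eta_\perp|^2}dt,
\]
the lemma follows from \eqref{w4}.
\end{proof}

The spectrum of $G_x$ therefore lies within $O(\delta)$ of $\{0,1\}$.

\begin{definition}
$P_x$ is the spectral projection of $G_x$ for the part of the spectrum near $1$. The \emph{ground state bundle} $E$ is the image of $P$. The map $W:H\to L^2(M,E)$ is
\[
(W\psi)(x):=\hbar^{-n/2}P_xG_x\psi .
\]
\end{definition}

Note that $(1-P)G$ is a bounded family times $G-G^2$, so $PG=G+\cO(\delta)$. Also, $P$ is $G$ times a bounded family, so a pointwise bound on a product $BG$ implies the same bound on $BP$.

\begin{lem}\label{frame}
There are constants $c,C>0$ such that $c\le W^*W\le C$. In particular, every fiber of $E$ is nonzero.
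\end{lem}
\begin{proof}
The upper bound holds because $G=\cO(1)$. For the lower bound, let $\psi$ be a unit vector. By \eqref{planch} and \eqref{w0},
\begin{equation}\label{mass}
\hbar^{-m/2}\int_{\R^m}\norm{G_z\psi}^2dz=c_0,\qquad
\hbar^{-m/2}\int_{\R^m}\norm{y^aG_z\psi}^2dz=O(1),
\end{equation}
where $c_0>0$ depends only on $m$ and $n$. I shall show that most of the first integral comes from near $M$.

Let $d(z)$ be the distance from $z$ to $M$. The vector-valued function
\[
\Phi(z)=\bigl(\chi(z)(z-\pi z),\,1-\chi(z)\bigr)
\]
vanishes on $M$, has bounded derivatives, and satisfies $|\Phi(z)|\ge c_1\min(d(z),1)$ for some $c_1>0$. As functions on $M$, we have $0=\Phi(z)+\Phi_a(\xi^a-z^a)$, with $\Phi_a$ bounded in $C^\infty(M)$ uniformly in $z$. Applying $Q$ gives
\[
\Phi(z)=-\sh\,Q(\Phi_a)y^a+O(\hbar).
\]
For fixed $R$ and $d(z)\ge R\sh$, it follows that
\[
R\norm{G_z\psi}\le C\sum_a\norm{y^aG_z\psi}+C\sh\,\norm{G_z\psi},
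\]
with $C$ independent of $R$. By \eqref{mass}, we can fix $R$ so that the region $d(z)<R\sh$ contributes at least $c_0/2$ to the first integral.

In that region, write $z=x+\sh\,\nu$, with $\nu$ normal at $x$. Then $G_z=\Op_x(\gamma(\cdot-\nu))$. The difference $\gamma(\eta-\nu)-e^{-|\nu|^2}\gamma(\eta)$ is $\nu\cdot\eta$ times a Schwartz function, so $G_z=e^{-|\nu|^2}G_x+\cO(\delta)$ by \eqref{w4}. Integrate first over $x$ and then over the components of $\nu$ in a measurable orthonormal frame. The Jacobian is $\hbar^{m/2-n}(1+o(1))$, so
\[
\frac{c_0}2\le C\hbar^{-n}\int_M\norm{G_x\psi}^2dx+O(\delta^2).
\]
Since $PG=G+\cO(\delta)$, this proves the lower bound. The last claim follows because $P$ is continuous and $M$ is connected.
\end{proof}

\subsection{The connection}
Define unitary connections on $M\times H$ and on $E$ by
\[
\tn_v:=\partial_v-i\hbar^{-1/2}y_{Jv},\qquad\nabla:=P\tn .
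\]
For a complex tangent vector $v$, put $G[v]:=\Op((v\cdot\eta)\gamma)$. Then $\sh\,\partial_vG=2G[v]$, and Lemma~\ref{weyl} gives
\begin{align}
y_vG&=G[v+iJv]+\cO(\delta),\label{g1}\\
[G,Q(f)]&=-2i\sh\,G[J\grad f]+\cO(\sh\,\delta).\label{g2}
\end{align}
By \eqref{g1}, the vectors in $E_x$ are ground states at $x$, with a uniform constant. Equation \eqref{g1} also gives
\begin{equation}\label{g3}
\sh\,\tn_vG=G[v-iJv]+\cO(\delta),
\end{equation}
where $\tn_vG$ denotes the map $\psi\mapsto\tn_v(G\psi)$. Applied to the coordinates, \eqref{g2} gives $[G,y_{Jv}]=2iG[v]+\cO(\delta)$, so $\sh\,[\tn_v,G]=\cO(\delta)$. Writing $P$ as a contour integral of the resolvent of $G$, we obtain
\begin{equation}\label{g4}
\sh\,[\tn_v,P]=O(\delta).
\end{equation}

\begin{lem}\label{curv}
$E$ is admissible with rate $\eps$.
\end{lem}
\begin{proof}
The curvature of $E$ is $P\tilde RP+P[\tn,P]\wedge[\tn,P]P$, where $\tilde R$ is the curvature of $\tn$. The second term is $O(\eps/\hbar)$ by \eqref{g4}.

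For the first term, let $u,v,w$ be constant vector fields in a Darboux chart. Put $h_v(x,x'):=J_xv\cdot(x'-x)$, so that $\tn_v=\partial_v-\frac i\hbar Q(h_v)$. Here $Q$ and Poisson brackets act in the variable $x'$, and I write $\partial'$ for derivatives in $x'$. By \eqref{dirac},
\[
i\hbar\tilde R(u,v)=Q(\Omega)+O(\eps),\qquad
\Omega:=\partial_uh_v-\partial_vh_u+\{h_u,h_v\}.
\]
On the diagonal $x'=x$,
\[
h_v=0,\qquad\partial'_wh_v=\omega(v,w),\qquad\{h_u,\,\cdot\,\}=\partial'_u .
\]
Differentiating the first two identities along the diagonal gives $\partial_uh_v=\omega(u,v)$ and $\partial_u\partial'_wh_v=-\partial'_u\partial'_wh_v$ there. The third gives $\{h_u,h_v\}=-\omega(u,v)$ and
\[
\partial'_w\{h_u,h_v\}=\partial'_u\partial'_wh_v-\partial'_v\partial'_wh_u .
\]
Hence $\Omega=\omega(u,v)$ and $\partial'_w\Omega=0$ on the diagonal. By \eqref{w3}, $Q(\Omega)P=\omega(u,v)P+O(\eps)$.
\end{proof}

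\section{Convergence}

We can now compare $Q$ with the Toeplitz quantization of its ground state bundle. The next lemma converts an intertwiner into an isometry.

\begin{lem}\label{polar}
Suppose that $c\le Z^*Z\le C$ with $c>0$, and that $ZQ(f)=Q'(f)Z+O(\kappa)$ for all $f$. Then the isometry $Z(Z^*Z)^{-1/2}$ satisfies the same relation.
\end{lem}
\begin{proof}
The relation and its adjoint give $[Z^*Z,Q(f)]=O(\kappa)$. By the holomorphic functional calculus, the same bound holds for $(Z^*Z)^{-1/2}$.
\end{proof}

\begin{thm}\label{main}
Let $Q$ be a strict quantization of $M$ with rate $\eps$. Then there is an admissible sequence $E$ with rate $\eps$ such that $Q$ is $O(\eps)$-equivalent to $T_E$. If $Q$ is regular, then $E$ can be taken to be its ground state bundle. If $H$ is finite-dimensional, then $E$ has finite rank.
\end{thm}
\begin{proof}
By Lemma~\ref{regular}, we may assume that $Q$ is regular. Let $E$ be its ground state bundle and let $T=T_E$. Regard $W\psi$ as a section of $S\otimes E$ of degree $0$. This changes $\nabla W$ only by $O(1)$.

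\emph{Step 1: an isometry.} By \eqref{g3} and \eqref{g4},
\begin{equation}\label{Whol}
\sh\,\nabla''W=O(\delta).
\end{equation}
So $\sh\,DW=O(\delta)$ by \eqref{weitz}, and $\Pi^\perp W=O(\delta)$ by Lemma~\ref{spec}(a). By Lemma~\ref{frame}, $Z:=\Pi W$ is bounded above and below.

Let $f$ be real and let $w=\grad f$. Equations \eqref{w3}, \eqref{g1} and \eqref{g2} give
\[
GQ(f)=fG+\sh\,G[w-iJw]+\cO(\sh\,\delta).
\]
With \eqref{g3} and \eqref{g4}, this becomes
\[
WQ(f)=(f+\hbar\nabla_w)W+O(\sh\,\delta).
\]
Apply $\Pi$ to this. For the first term,
\[
\Pi fW=T(f)Z+\Pi f\Pi^\perp W=T(f)Z+O(\sh\,\delta).
\]
For the second, split $w$ into its parts $w'$ and $w''$ of types $(1,0)$ and $(0,1)$. Then $\hbar\nabla_{w''}W=O(\sh\,\delta)$ by \eqref{Whol}, and by Lemma~\ref{spec}(b),
\[
\hbar\Pi\nabla_{w'}=-(\hbar\nabla_{w''}\Pi)^*+O(\hbar)=O(\sh\,\delta).
\]
Thus $Z$, and by Lemma~\ref{polar} the isometry $U:=Z(Z^*Z)^{-1/2}$, satisfy
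\begin{equation}\label{inter}
ZQ(f)=T(f)Z+O(\sh\,\delta),\qquad UQ(f)=T(f)U+O(\sh\,\delta).
\end{equation}

\emph{Step 2: $U$ is onto.} Suppose that $H':=\Hi\ominus UH$ is nonzero along a subsequence. By \eqref{inter}, the projection onto $H'$ commutes with $T(f)$ up to $O(\sh\,\delta)$. Compression to $H'$ therefore preserves products of two Toeplitz operators up to $O(\hbar\eps)$. By Thm.~\ref{converse}, the compression of $T$ to $H'$ is a regular strict quantization of rate $\eps$. Let $E'$ be its ground state bundle, which is nonzero by Lemma~\ref{frame}.

Fix $x$. By \eqref{inter}, the orthogonal sum $ZE_x\oplus E'_x\subset\Hi$ consists of ground states of $T$ at $x$, with a uniform constant. By Lemma~\ref{gauss}, $\lambda_x$ is injective on this sum. To reach a contradiction, it suffices to show that $\lambda_x$ already maps $ZE_x$ onto $E_x$.

Let $\phi\in E_x$ be a unit vector, and let $\sigma$ be the blow-up of $W\phi$ at $x$. Then $\sigma(0)=G_x\phi=\phi+O(\delta)$. The pointwise bounds in \eqref{g3} and \eqref{g4}, together with \eqref{radial}, show that $\sigma$ is uniformly Lipschitz on $\mathbb B$. Since $W\phi=Z\phi+O(\delta)$, Lemma~\ref{gauss} shows that
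\[
\sigma-e^{-|\eta|^2/4}\lambda_xZ\phi
\]
is $O(\delta)$ in $L^2(\mathbb B)$. Being uniformly Lipschitz, this function is $o(1)$ at $\eta=0$. So $\lambda_xZ=1+o(1)$ in norm on $E_x$, and this operator is invertible.
\end{proof}

\begin{definition}
A \emph{model} for a quantization $Q$ of rate $\eps$ is an admissible sequence $E$ of rate $\eps$ such that $T_E$ is $O(\eps)$-equivalent to $Q$.
\end{definition}

Toeplitz maps are contractions, and \eqref{w3} provides an approximate eigenvector for every value of $f$. So $\norm{Q_N(f)}\to\norm f_\infty$ for every strict quantization.

The order of the error in Thm.~\ref{main} is optimal, for every $M$ and every $\eps\ge\hbar$. To see this, let $T$ be a Toeplitz quantization of rate $\eps$, and choose $0\le f\le1$ with $f(x_0)=0$ and $f(x_1)=1$. By \eqref{w3} at $x_1$, $\norm{T(f)}\ge1-C\eps$ for some $C$. Then
\[
Q(g):=T(g)+(C+1)\eps\,(g(x_1)-g(x_0))
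\]
is a strict quantization of rate $\eps$ with $\norm{Q(f)}\ge1+\eps$. Every Toeplitz operator with symbol $f$ has norm at most $1$.

\section{Vector Bundles}

Let $Q$ be any strict quantization. Let $\bA_0\subset\prod_N\A_N$ be the ideal of null sequences, and let $\bA$ be the closure of $Q(C^\infty(M))+\bA_0$. Since $\norm{Q_N(f)}\to\norm f_\infty$, we have $\bA/\bA_0=C(M)$. Following \cite{haw}, a \emph{quantization} of a vector bundle $V$ is a finitely generated, projective left $\bA$-module whose push-forward to $C(M)$ is the module $\Gamma(V)$ of continuous sections.

Take $E$ and $U$ from the proof of Thm.~\ref{main}. Let $V$ be a complex vector bundle of finite rank with an arbitrary connection. Norms are taken with respect to any Hermitian metric on $V$. Hawkins' construction can now be carried out with $E$ in place of his line bundle.

\begin{definition}
$D_V$ is the Dirac operator on $S\otimes V^*\otimes E$, and $\Pi^V$ is the orthogonal projection onto $\Hi^V:=\ker D_V$. For $v\in\Gamma(V)$,
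\[
T^V(v):=U^*\Pi v:\Hi^V\to H .
\]
$V_N$ is the left $\A_N$-module generated by these operators. $\bV$ is the set of sequences $v_N\in V_N$ such that $\norm{v_N-T_N^V(v)}\to0$ for some $v\in\Gamma(V)$.
\end{definition}

\begin{thm}\label{modules}
For every strict quantization of a compact symplectic manifold, $\bV$ is a quantization of $V$. It depends functorially on $V$ with respect to covariantly constant bundle maps.
\end{thm}

As elsewhere, finitely many $N$ are discarded. For a matrix quantization these need not depend on $V$, since each $V_N$ is finite-dimensional and hence projective.

\begin{proof}
If $\phi:V\to V'$ is covariantly constant, then $\phi^*$ intertwines the Dirac operators and maps $\Hi^{V'}$ to $\Hi^V$. We have $T^{V'}(\phi v)=T^V(v)\phi^*$, so composition with $\phi^*$ defines the functor on morphisms.

Next we check that
\begin{equation}\label{inA}
T^V(v)\,T^V(v')^*\in\A_N ,
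\end{equation}
which is automatic for a matrix quantization. Since $G$ and $P$ take values in $\A_N$, $W$ lies in the Hilbert module $L^2(M,S)\otimes\A_N$. Compress $\tn$ to $E$ and to its complement. The direct sum of the two Dirac operators is a fixed self-adjoint Dirac operator on $S\otimes V^*$, plus a continuous section of $\End(S\otimes V^*)\otimes\A_N$. By a Neumann series, the resolvent of its self-adjoint double $\left(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\right)$ lies in $\mathcal K\otimes\A_N$, where $\mathcal K$ denotes the compact operators. Multiplying by $P$ and using the gap in Lemma~\ref{twist}, we see that $\Pi^V$ and $\Pi$ lie in $\mathcal K\otimes\A_N$. So $U\in L^2(M,S)\otimes\A_N$, and \eqref{inA} follows.

Choose a smooth isometric embedding $j:V^*\to M\times\co^l$, and let $e=jj^*$. The components of $j$ are sections of $V$, and $w\mapsto wj$ identifies the module of row vectors $C(M)^le$ with $\Gamma(V)$. Let $\tau:=T^V(j):\Hi^V\to H^l$. By Lemma~\ref{twist}, $\Pi j=j\Pi^V+O(\sh)$. Therefore
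\begin{equation}\label{tau}
\begin{gathered}
\tau^*\tau=1+o(1),\qquad\tau\tau^*=Q(e)+o(1),\\
U^*T(w)U\,\tau=T^V(wj)+o(1)
\end{gathered}
\end{equation}
for $w\in C(M)^l$. By \eqref{inA} and \eqref{tau}, the projections $\tilde e_N$ onto the range of $\tau$ form an element $\tilde e\in M_l(\bA)$ that lifts $e$.

Let $\rho\in M_l(\A_N)$ be the inverse of $\tau\tau^*$ on its range. Then $T^V(v)=(T^V(v)\tau^*\rho)\tau$, so $V_N=\A_N^l\tau$. Thus $a\mapsto a\tau$ is a bijection $\A_N^l\tilde e_N\to V_N$, and it preserves norms up to a factor $1+o(1)$. By the last relation in \eqref{tau}, it carries $\bA^l\tilde e$ onto $\bV$. The module $\bA^l\tilde e$ is finitely generated and projective, with push-forward $C(M)^le\cong\Gamma(V)$.
\end{proof}

\subsection{Growth of modules}
For a matrix quantization, every finitely generated $\A_N$-module has the form $\Hom(L,H_N)$. Its \emph{rank} is $\dim L$.

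\begin{thm}\label{growth}
Let $E$ be a model for a matrix quantization of rate $\eps$. Let $\bV$ be any quantization of $V$, and let $V_N$ be its component over $\A_N$. For $N$ sufficiently large,
\[
\rk V_N=\int_M\ch V^*\wedge\ch E_N\wedge\td TM .
\]
In particular,
\begin{equation}\label{dim}
\dim H_N=\rk E_N\cdot\frac{\vol M}{(2\pi\hbar)^n}\,(1+O(\eps)).
\end{equation}
\end{thm}
\begin{proof}
Any two quantizations of $V$ have equal ranks for large $N$ \cite[Thm.~1.2]{haw}. So we may use the one constructed above, which for matrices makes sense with any model. Since $\tau$ is injective, $V_N=\Hom(\Hi^V,H)$. By Lemma~\ref{twist}, $\dim\Hi^V$ is the index of $D_V$, which is given by the Atiyah--Singer theorem. For \eqref{dim}, take $V$ trivial and represent $\ch E$ by the trace of $\exp(iR^E/2\pi)$.
\end{proof}

Thus every matrix quantization has an integer multiplicity $\rk E_N\geq1$, and it has asymptotically that many states per Planck cell.

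\section{Classification}

To compare two models we need a gauge transformation with a bounded derivative. Their ranks may be unbounded, so the bound must not depend on the rank.

\begin{lem}\label{lip}
For each $K$ there is a $C$ with the following property. If $F$ and $F'$ are isomorphic Hermitian bundles of finite rank over $M$, with unitary connections of curvature at most $K$, then there is a smooth unitary isomorphism $\phi:F\to F'$ with $\norm{\nabla\phi}\le C$.
\end{lem}
\begin{proof}
Fix a cover by $l$ geodesic balls, and a subordinate smooth partition $\sum\rho_i^2=1$. Let $r=\rk F$. Radial gauges give unitary frames $g_i:\co^r\to F$ with bounded covariant derivatives. Then $j=(\rho_ig_i^*)_i$ is an isometric embedding $F\to M\times\co^{lr}$ with bounded derivative. The projection $p=jj^*$ is uniformly Lipschitz, and its diagonal blocks are the scalars $\rho_i^2$. Define $j'$ and $p'$ in the same way.

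If the lemma fails, there is a sequence of pairs, indexed by $\alpha$, whose best constants tend to infinity. It suffices to find, along a subsequence, smooth matrix functions $w_\alpha$ with bounded derivatives such that $j_\alpha'^*w_\alpha j_\alpha$ is within $\frac14$ of a unitary. The unitary parts of these maps then have bounded derivatives, which is a contradiction. We may assume that $r_\alpha$ is constant or tends to infinity.

Suppose that $r_\alpha$ is constant. By the Arzel\`a--Ascoli theorem, we may assume that $p_\alpha$ and $p'_\alpha$ converge uniformly. The limits are equivalent projections. One smooth approximation to a partial isometry between them serves for all large $\alpha$.

Now suppose that $r_\alpha\to\infty$, and let $\cR=\prod_\alpha M_{r_\alpha}(\co)$. By equicontinuity, $p=(p_\alpha)$ and $p'=(p'_\alpha)$ are projections in $M_l(C(M,\cR))$. Smooth $\cR$-valued functions are dense, so it suffices to prove that $p$ and $p'$ are equivalent.

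First, they have the same $K$-class. We have $K_1(\cR)=0$, and $K_0(\cR)$ is the group of integer sequences that are $O(r_\alpha)$. The K\"unneth theorem gives $K_0(C(M,\cR))=K^0(M)\otimes K_0(\cR)$. This group injects into $\prod_\alpha K^0(M)$, as one checks on each cyclic summand of $K^0(M)$: a sequence in $K_0(\cR)$ whose terms are all divisible by $d$ is divisible by $d$ in $K_0(\cR)$. Hence $[p]=[p']$.

Second, $p$ has a large trivial summand. Take a finite set $\Sigma\subset M$, and let $t=\lfloor r/(l|\Sigma|+1)\rfloor$. Choose isometries $\zeta_1,\dots,\zeta_l:\co^t\to\co^r$ successively, so that $\zeta_i^*p_{ii'}(x)\zeta_{i'}=0$ for all $i'<i$ and $x\in\Sigma$. This is possible because at each stage the range of $\zeta_i$ need only be orthogonal to a subspace of dimension at most $l|\Sigma|t$. The column $\zeta=(\zeta_i)$ satisfies $\zeta^*p\zeta=1$ on $\Sigma$. For a sufficiently dense $\Sigma$, independent of $\alpha$, we have $\zeta^*p\zeta\ge\frac12$ everywhere. So a constant projection with ranks $t_\alpha$ is equivalent to a subprojection of $p$.

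Let $p_0\in\cR$ be a projection with ranks $\lfloor t_\alpha/(m+1)\rfloor$. After finitely many $\alpha$ are discarded, these ranks are at least a fixed positive multiple of $r_\alpha$. So $p$ and $p'$ become equivalent after enough copies of $p_0$ are added, and $p$ contains $m+1$ copies of $p_0$.

Warfield's theorem \cite[\S1]{war} states that if the endomorphism ring of a module $L$ has Bass stable rank at most $s$, and $L^s$ is a summand of $L_1$, then $L_1\oplus L\cong L_2\oplus L$ implies $L_1\cong L_2$. For the module defined by $p_0$, this ring is $C(M,p_0\cR p_0)$, a quotient of $C(\mathbb T^m,p_0\cR p_0)$. The invertible elements are dense in $p_0\cR p_0$, so its topological stable rank is $1$. By \cite{rie}, that rank increases by at most $1$ on tensoring with $C(\mathbb T)$, does not increase in quotients, and bounds the Bass stable rank. We may therefore take $s=m+1$ and cancel the copies of $p_0$ one at a time.
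\end{proof}

I shall also use Lin's theorem \cite[Thm.~2.10]{lin}, in the following sequential form. Let $\varphi_N,\varphi'_N:C(M)\to M_{d_N}(\co)$ be unital, completely positive and asymptotically multiplicative. Suppose that their normalized traces converge to the same measure of full support. Suppose also that they agree, for large $N$, on each given element of the $K$-theory of $C(M)$ with coefficients in $\Z$ or $\Z/d$. Then they are $o(1)$-equivalent.

\begin{thm}\label{class}
Let $Q$ and $Q'$ be matrix quantizations with the same $\hbar$, and let $E$ and $E'$ be models for them.
\begin{enumerate}
\item $Q$ and $Q'$ are $o(1)$-equivalent if and only if $[E_N]=[E'_N]$ in $K^0(M)$ for all large $N$.
\item If the quantizations and their models have rate $\hbar$, then the following are equivalent:
\begin{enumerate}
\item $Q$ and $Q'$ are $O(\hbar)$-equivalent;
\item $Q$ and $Q'$ are $o(\sh)$-equivalent;
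\item $E_N\cong E'_N$ as topological vector bundles for all large $N$.
\end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
We may replace $Q$ and $Q'$ by $T=T_E$ and $T'=T_{E'}$.

(1) Let $Y$ be a finite complex and $e\in M_l(C(M\times Y))$ a projection, which we may take to be smooth along $M$. Applying $T$ in the first variable gives an approximate projection over $Y$, and so a class in $K^0(Y)$. The estimates \eqref{tau} are uniform over $Y$. They identify this class with the bundle of kernels of the Dirac operators twisted by $E$ and $e$. By the index theorem for families \cite{as}, it equals $\mathrm{pr}_!([E]\cdot[e])$, where $\mathrm{pr}:M\times Y\to Y$ is the projection.

Quantizations that are $o(1)$-equivalent give the same class for large $N$. Take $Y=M$, and replace $[e]$ by the Gysin class of the diagonal, which is a difference of two such classes. The resulting class is $[E]$, so $[E]=[E']$.

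Conversely, if $[E]=[E']$, then $\dim H=\dim H'$ and all these classes agree. Taking $Y$ to be a circle, or the product of a circle and a Moore space, verifies the $K$-theoretic hypothesis of Lin's theorem. Any limit point of the normalized traces is a probability measure that annihilates Poisson brackets, by \eqref{dirac}. It is thus invariant under all Hamiltonian flows, so it is the normalized Liouville measure. Lin's theorem now applies.

(2) Clearly (a) implies (b). Assume (b). Since $T$ is regular, it has a ground state bundle $\hat E$. This is a model for $T$ by Thm.~\ref{main}, so $\rk\hat E=\rk E$ by (1). Lemma~\ref{gauss} gives an injective bundle map $\hat E\to E$, so $\hat E\cong E$. Likewise, $\hat E'\cong E'$. After conjugation, the operators $y^a$ for $T$ and $T'$ differ by $o(1)$. Hence so do the operators $G_x$ and the projections $P_x$, uniformly in $x$. This gives $\hat E\cong\hat E'$, and (c) follows.

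Assume (c). Tensoring $E$ and $E'$ with the dual of an admissible line bundle of rate $\hbar$ makes their curvatures bounded. By Lemma~\ref{lip}, we can identify $E$ with $E'$ so that $D-D'=O(1)$. By Lemma~\ref{spec}(a), $\Pi'^\perp\Pi$ and $\Pi^\perp\Pi'$ are then $O(\sh)$. So $Z=\Pi'\Pi:\Hi\to\Hi'$ is invertible, with $Z^*Z=1+o(1)$, and
\[
T'(f)Z-ZT(f)=\Pi'\Pi^\perp f\Pi-\Pi'f\Pi'^\perp\Pi=O(\hbar).
\]
Lemma~\ref{polar} gives (a).
\end{proof}

The two classifications differ. Atiyah and Rees \cite{ar} showed that there is a nontrivial topological bundle $F$ of rank $2$ over $\mathbb{CP}^3$ with vanishing Chern classes. Since $K^0(\mathbb{CP}^3)$ is torsion-free, $[F]=2$. The Toeplitz quantizations of $\mathsf O(N)\otimes F$ and $\mathsf O(N)\otimes\co^2$, where $\mathsf O(1)$ is the hyperplane bundle, are therefore $o(1)$-equivalent but not $o(\sh)$-equivalent.

The geometric quantizations of \cite{ikp} are matrix quantizations of rate $\hbar=1/N$. Conjecture~1.10 of that paper asserts that two of them are $O(\hbar)$-equivalent whenever their Hilbert spaces have the same dimensions. Part (2) of Thm.~\ref{class} gives the correct criterion, and it has this consequence.

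\begin{cor}\label{conj}
The conjecture holds on every closed surface if $\dim H_N=o(N^2)$. It fails on $S^2$ with $\dim H_N=N(N+1)$, and it fails on $S^2\times S^2$ even in multiplicity one.
\end{cor}
\begin{proof}
On a surface, \eqref{dim} reads $\dim H=\rk E\,(N\vol M/2\pi+O(1))$. If $\dim H=\dim H'=o(N^2)$, then both ranks are $o(N)$. Their difference is then $o(1)$, so they are equal. By the index formula the degrees are equal too, and hence $E\cong E'$.

On $S^2$, take $\mathsf O(N)^{\oplus N}$ and $\mathsf O(N-1)^{\oplus(N+1)}$. On $S^2\times S^2$, take $\mathsf O(N+1,N)$ and $\mathsf O(N,N+1)$. These define ordinary Berezin--Toeplitz quantizations, or direct sums of copies of one, so they satisfy the axioms of \cite{ikp} (see \cite{bms,mm2}). In each pair the dimensions agree and the $K$-classes do not. By Thm.~\ref{class}(1), the quantizations are not even $o(1)$-equivalent.
\end{proof}

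I have not classified quantizations by infinite-dimensional algebras. Nor have I classified matrix quantizations of a rate $\eps\gg\hbar$ up to $O(\eps)$, which would seem to require a quantitative form of Lemma~\ref{lip}.

\appendix
\section{Spectral Estimates}

Let $F$ be admissible with rate $\eps$. When $F$ is a fixed bundle times a power of a prequantum line bundle, the results below are known; see \cite[Appendix]{haw} and \cite{mm1,mm2}. Part (c) of Lemma~\ref{spec} is a form of Tuynman's formula \cite{tuy}. We need proofs that use neither derivatives of the curvature nor a bound on the rank.

Infinite rank causes no difficulty. After a complementary bundle is added, $D$ is a bounded perturbation of the untwisted operator tensored with the identity. So it is self-adjoint on the first Sobolev space, and its kernel consists of smooth sections.

Write $\cl$ for Clifford multiplication, with $\cl(u)^2=-|u|^2$, and let $(t_i)$ be an orthonormal frame. The Lichnerowicz formula gives
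\begin{align*}
D^2&=\nabla^*\nabla+\tfrac12\cl(t_i)\cl(t_j)R^F(t_i,t_j)+O(1)\\
&=\nabla^*\nabla+\hbar^{-1}(2\q-n+O(\eps)).
\end{align*}
Since $d\omega=0$, Stokes' theorem applied to $\langle s,\nabla s\rangle\wedge\omega^{n-1}$ gives
\[
\nabla^*\nabla=2\nabla''^*\nabla''+\tfrac i2R^{S\otimes F}(t_j,Jt_j).
\]
The last term is $\hbar^{-1}(n+O(\eps))$. Therefore
\begin{equation}\label{weitz}
\hbar D^2=2\hbar\nabla''^*\nabla''+2\q+O(\eps),
\end{equation}
where the error is a bundle endomorphism.

\begin{lem}\label{spec}
For $f,g\in C^\infty(M)$, the following hold.
\begin{enumerate}
\item[(a)] $\Hi$ is even, and $\hbar D^2\ge1$ on its orthogonal complement.
\item[(b)] $\sh\,\nabla\Pi=O(1)$ and $\Pi^\perp f\Pi=O(\sh)$. Both $\sh\,\nabla''\Pi$ and $\q\Pi$ are $O(\delta)$.
\item[(c)] $T(f)=(f+\hbar\nabla_{\grad f})\Pi+O(\sh\,\delta)$.
\item[(d)] $T(f)T(g)=T(fg)-\frac\hbar2T(\grad f\cdot\grad g-i\{f,g\})+O(\hbar\eps)$.
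\end{enumerate}
\end{lem}
\begin{proof}
Let $\Delta$ be the restriction of $\hbar D^2$ to odd forms. By \eqref{weitz}, $\Delta\ge1$. The even and odd parts of $D^2$ have the same nonzero spectrum, which proves (a). Part (b) follows from the Lichnerowicz formula, from \eqref{weitz}, and from $Df\Pi=\cl(df)\Pi$.

For the rest, take $f$ and $g$ real. Let $s,s'\in\Hi$ be unit vectors, and put $\phi=\cl(df)s$ and $\phi'=\cl(dg)s'$. These are odd, and $\Pi^\perp fs=\hbar D\Delta^{-1}\phi$. On odd forms, let
\[
B:=2\hbar\nabla''^*\nabla''+2(\q-1).
\]
Then $0\le B\le\Delta$ and $\Delta-2=B+O(\eps)$. By (b), $\sh\,\nabla''\phi$ is $O(\delta)$, and so is the part of $\phi$ of degree greater than $1$. Thus $B^{1/2}\phi=O(\delta)$, and likewise for $\phi'$. It follows that
\begin{equation}\label{eig}
\Delta^{-1/2}(\Delta-2)\phi=O(\delta),\qquad\langle\phi,(\Delta-2)\phi'\rangle=O(\eps).
\end{equation}
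The first estimate gives $\Pi^\perp fs=\frac\hbar2D\phi+O(\sh\,\delta)$. Since $D\phi=-2\nabla_{\grad f}s+O(1)$, this proves (c).

Next, use \eqref{eig} and the identity
\[
\Delta^{-1}=\tfrac12-\tfrac14(\Delta-2)+\tfrac14(\Delta-2)\Delta^{-1}(\Delta-2).
\]
They give
\begin{align*}
\langle s,(T(f)T(g)-T(fg))s'\rangle&=-\hbar\langle\phi,\Delta^{-1}\phi'\rangle\\
&=\tfrac\hbar2\langle s,\cl(df)\cl(dg)s'\rangle+O(\hbar\eps).
\end{align*}
The block of $\cl(df)\cl(dg)$ from degree $0$ to degree $0$ is the scalar $-\grad f\cdot\grad g+i\{f,g\}$. After this scalar is subtracted, what remains has the form $\q\Gamma_1+\Gamma_2\q$, for smooth endomorphisms $\Gamma_1,\Gamma_2$ of $S$. For any such endomorphism $\Gamma$, \eqref{weitz} gives
\[
0=\langle\hbar D^2s,\Gamma s'\rangle=2\hbar\langle\nabla''s,\nabla''\Gamma s'\rangle+2\langle\q s,\Gamma s'\rangle+O(\eps).
\]
By (b), the first term on the right is $O(\eps)$. So $\Pi\q\Gamma\Pi$ and its adjoint are $O(\eps)$, which proves (d).
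\end{proof}

\begin{lem}\label{twist}
Let $V$ and $V'$ be fixed bundles with arbitrary connections. Then $\Hi^V$ is even, $D_V$ maps the even forms onto the odd forms, and $\norm{D_Vs}\ge\frac12\hbar^{-1/2}\norm s$ for $s\perp\Hi^V$. For any smooth bundle map $j:V^*\to V'^*$,
\[
\Pi^{V'}j-j\Pi^V=O(\sh).
\]
\end{lem}
\begin{proof}
With a unitary connection on $V$, the sequence $V^*\otimes E$ is admissible. The operator $D_V$ differs from the corresponding Dirac operator by an odd operator that is $O(1)$. By Lemma~\ref{spec}(a), both $D_V$ and $D_V^*$ are bounded below by $\frac12\hbar^{-1/2}$ on odd forms. This proves the first three claims.

Since $D_{V'}j-jD_V=O(1)$, it follows that $(1-\Pi^{V'})j\Pi^V=O(\sh)$. The same estimate for $j^*$ gives $\Pi^{V'}j(1-\Pi^V)=O(\sh)$. Subtracting one from the other proves the last claim.
\end{proof}

\end{document}
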